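\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\FF{\mathbb F}
\newcommand\Val{\mathbf{Val}}
\newcommand\one{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}
\newcommand\ot{\otimes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Structure of the quaternionic valuation algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J.~Fu described the algebra of continuous, translation-invariant, $U(n)$-invariant convex valuations by generators and relations. We solve the corresponding problem on $\HH^n$ for every $n$. The algebra $\Val^{Sp(n)}$ is a quotient of an explicit algebra with $21$ generators of degree at most $4$, and the relations that depend on $n$ are derived from a single algebraic power series. Taking invariants gives $\Val^{Sp(n)U(1)}$ and $\Val^{Sp(n)Sp(1)}$. We also express the kinematic formulas of the three groups as finite sums of zonal polynomials.
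\end{abstract}

\maketitle

\section{Introduction}

Let a compact group $G$ act orthogonally on a euclidean space and transitively on its unit sphere. Alesker \cite{A1,A2,A3} proved that the continuous valuations invariant under $G$ and translations form a finite-dimensional graded algebra $\Val^G$. In \cite{Fu}, Fu showed that this algebra encodes the kinematic formulas of $G$, and that
\[
\Val^{U(n)}\simeq\R[s,t]/(f_{n+1},f_{n+2}),\qquad \sum f_k=\log(1+s+t).
\]
His theorem underlies the integral geometry of $\C^n$ \cite{BF2} and of the complex space forms \cite{BFS}.

The connected groups in question are $SO(n)$, $U(n)$, $SU(n)$, $G_2$, $Spin(7)$, $Spin(9)$, and the three quaternionic series $Sp(n)$, $Sp(n)U(1)$, $Sp(n)Sp(1)$. Bernig treated $SU(n)$, $G_2$ and $Spin(7)$ \cite{B2,B3}, and Kotrbat\'y and Wannerer treated $Spin(9)$ \cite{KW}. For the quaternionic series Bernig computed the dimensions \cite{B4}. The algebra was determined for $\HH^1$ by Bernig \cite{B1}, and for $Sp(2)Sp(1)$ by Bernig and Solanes \cite{BS}, who observed that their four generators no longer suffice when $n\ge3$. To our knowledge not even a set of generators was known for general $n$. We settle these remaining series (Theorem \ref{thm:main} below). Write $Q^\#$ for the adjugate of a matrix $Q$.

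\begin{maintheorem}
Let $\cQ$ be the commutative graded $\R$-algebra generated by $t,c,z$, of degrees $1,3,4$, and by the entries of symmetric $3\times3$ matrices $Q,U,W$, of degrees $2,3,4$, subject to the relations \eqref{eq:rel}. For every $n\ge1$,
\[
\Val^{Sp(n)}\simeq\cQ/J_n,
\]
where $J_n$ is generated by explicit derivatives, listed in Section \ref{sec:statement}, of the homogeneous terms of the power series
\[
u\Big[(u^2-\tr Q)^2-4\tr Q^\#-8uc+8t\tr U+\frac{4t}{u}\tr W-\frac{12t^2}{u^2}z\Big]^{-1/2},\quad u=1-t.
\]
The algebras $\Val^{Sp(n)U(1)}$ and $\Val^{Sp(n)Sp(1)}$ are the invariants of $SO(2)$ and $SO(3)$, acting on $Q,U,W$ by conjugation.
\end{maintheorem}

The algebra $\cQ$ is the inverse limit of the $\Val^{Sp(n)}$. Unlike its real and complex counterparts $\R[t]$ and $\R[s,t]$, it has nonzero nilpotents. The kinematic formulas are given in Theorem \ref{thm:kin}. Our relations are not minimal, and we do not select a monomial basis for finite $n$; we return to these points in the last section.

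\section{General results}

Let $V$ be a euclidean space of dimension $m\ge2$ with unit sphere $S$. Let $G\subset O(V)$ be compact and transitive on $S$, with $-1\in G$ and Haar probability measure $dg$. We call a convex body $K$ \emph{smooth} if its boundary is smooth and positively curved, and we write $H_K$ for its support function. The kinematic operators are
\[
k_G(\phi)(K,L)=\int_{G\ltimes V}\phi(K\cap\bar gL)\,d\bar g,\qquad
a_G(\phi)(K,L)=\int_G\phi(K+gL)\,dg .
\]
We use the following known results.

\begin{theorem}[\cite{A1,A2,A3,A4,BF1}]\label{thm:known}\hfill
\begin{itemize}
\item $\Val^G$ is finite-dimensional, and is spanned by the valuations $\mu_L=\int_G\vol(\,\cdot+gL)\,dg$ with $L$ smooth.
\item $\Val^G$ carries a commutative convolution, with unit $\vol$, such that $\phi*\mu_L=\int_G\phi(\,\cdot+gL)\,dg$.
\item The Alesker--Fourier transform $\FF$ is an $O(V)$-equivariant involution of the even smooth valuations that maps $\Val^G_k$ onto $\Val^G_{m-k}$. It satisfies $\FF(\phi*\psi)=\FF\phi\cdot\FF\psi$ and $k_G=(\FF\ot\FF)a_G\FF$.
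\item If $\pi$ is the orthogonal projection onto $V'\subset V$, then $\FF$ intertwines restriction to $V'$ with the push-forward $\pi_*$, which takes $\vol(\,\cdot+L)$ to $\vol_{V'}(\,\cdot+\pi L)$.
\end{itemize}
\end{theorem}

The rest of this section recasts known material in a form suited to computation. The operator $D$ below is a version of the Rumin operator. Proposition \ref{prop:model} corresponds to the kernel theorem of \cite{BB} (cf.\ \cite{B4}) and the convolution formula of \cite{BF1}; see also \cite{Be}. The idea of Proposition \ref{prop:kin} is that of \cite{B5,W}. We include proofs in order to fix signs and constants.

\subsection{Double forms}\label{sec:double}

Let $\cD$ be the algebra of smooth sections of $\bigwedge(T^*S\oplus T^*S)$. A local orthonormal frame $e_j$ has dual coframes $\xi_1^j$ and $\xi_2^j$ in the two summands. We give these odd elements degree $\frac12$. Let $x$ be the position vector and put
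\[
\xi_a=\sum\xi_a^je_j,\qquad t=\sum\xi_1^j\xi_2^j,\qquad \nabla_a=\sum\xi_a^j\nabla_{e_j}\qquad(a=1,2),
\]
where $\nabla$ is the Levi-Civita connection. The $\nabla_a$ are odd derivations. On the components of the $V$-valued forms $x,\xi_1,\xi_2$ they act by
\begin{equation}\label{eq:nabla}
\nabla_ax=\xi_a,\qquad \nabla_1\xi_1=\nabla_2\xi_2=0,\qquad \nabla_2\xi_1=-\nabla_1\xi_2=tx,
\end{equation}
and $\nabla_at=0$. The group $SL_2$ acts on the index $a$ and fixes $t$. Its Lie algebra is spanned by the derivations $E_+:\xi_2\mapsto\xi_1\mapsto0$, $E_-:\xi_1\mapsto\xi_2\mapsto0$ and $E_0=[E_+,E_-]$. Evaluating on $x,\xi_1,\xi_2$ gives
\begin{gather*}
\nabla_1^2=-tE_+,\qquad \nabla_2^2=tE_-,\qquad \nabla_1\nabla_2+\nabla_2\nabla_1=tE_0,\\
[E_+,\nabla_2]=\nabla_1,\qquad [E_-,\nabla_1]=\nabla_2 .
\end{gather*}
Let $\langle\,\cdot\,\rangle$ be the equivariant projection onto the $SL_2$-invariants, and put
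\[
\Omega=\tfrac12(\nabla_1\nabla_2-\nabla_2\nabla_1),\qquad DF=(t+\Omega)\langle F\rangle .
\]
The operator $\Omega$ commutes with $SL_2$. Call a form \emph{closed} if it is killed by $\nabla_1,\nabla_2,E_\pm,E_0$. Let $\cN$ denote the sum of the images of these five operators, in whichever algebra is under discussion.

\begin{lemma}\label{lm:D}
The form $DF$ is closed, $D\cN=0$, and $D(\tau F)=\tau DF$ for closed $\tau$. If $F,F'$ are even, then $F\,\Omega F'\equiv F'\,\Omega F$ and $F\,DF'\equiv F'DF$ modulo $\cN$. If they are $SL_2$-invariant, then
\begin{equation}\label{eq:leibniz}
D(FF')=F\,DF'+F'DF-tFF'+\nabla_1F\,\nabla_2F'+\nabla_1F'\,\nabla_2F .
\end{equation}
\end{lemma}

\begin{proof}
For invariant $F$ we have $\nabla_1DF=t\nabla_1F-tE_+\nabla_2F=0$. For any $F$,
\[
D\nabla_1F=\langle(t-\nabla_2\nabla_1)\nabla_1F\rangle=t\langle\nabla_1F+\nabla_2E_+F\rangle=t\langle E_+\nabla_2F\rangle=0 .
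\]
The same statements for $\nabla_2$ follow from $\nabla_2=[E_-,\nabla_1]$. The rest is the Leibniz rule.
\end{proof}

The \emph{top coefficient} of $F$ is the coefficient of $t^{m-1}/(m-1)!$, and $\int F$ is its integral over $S$. By the divergence theorem and $SL_2$-invariance, $\int$ vanishes on $\cN$. The algebra $\cD^G$ consists of the invariants of a stabilizer in one fibre. So it is finite-dimensional, and the pairing $\int FF'$ on it is perfect. Under this pairing the closed forms are the annihilator of $\cN$.

\subsection{$\Val^G$ in terms of double forms}

For a function $H$ on $S$ we have $DH=\sum r_{jl}\xi_1^j\xi_2^l$, where $r=\operatorname{Hess}H+H\cdot\mathrm{id}$. Hence, for smooth $K$, the top coefficient of $e^{DH_K}$ is $\det r$, the density of the surface area measure of $K$. Put
\[
[F](K)=\int Fe^{DH_K},\qquad F_L=\sum_{j\ge0}\frac{H_L(DH_L)^j}{(j+1)!}.
\]
Both $[F](K)$ and $\int FF_K$ are integrals of smooth forms over the normal cycle of $K$, which is the graph of the gradient of $H_K$. They therefore extend to continuous valuations, and $[F]$ is translation-invariant. Integrating the first variation of volume along $K+sL$ gives $\vol(K+L)=\vol(K)+[F_L](K)$. Let a bar denote the average over $G$. Then
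\begin{equation}\label{eq:mu}
\mu_L=\vol+[\bar F_L],\qquad \tau_L:=\overline{e^{DH_L}}=1+D\bar F_L .
\end{equation}

\begin{proposition}\label{prop:model}\hfill
\begin{enumerate}
\item The map $F\mapsto[F]$ induces an isomorphism $\cD^G/\cN\to\bigoplus_{k<m}\Val^G_k$, taking degree $k-1$ to degree $m-k$.
\item $[F]*[F']=[F\,DF']$ for $F,F'\in\cD^G$.
\item For $1\le k<m$, the operator $D$ maps $(\cD^G/\cN)_{k-1}$ isomorphically onto the closed forms of degree $k$ in $\cD^G$.
\item $\pi_*[F]=[F|_{S\cap V'}]$ for $F\in\cD^G$ and $\dim V'\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the $\tau_L$ span the closed forms in $\cD^G$. Given such a form $\tau$, put $\phi(K)=\int\tau F_K$. By Lemma \ref{lm:D}, the variation of $\phi$ in the direction $\dot H$ is
\[
\int\dot H\tau e^{DH_K}=\int\dot H\tau+\int\tau F_K\,D\dot H .
\]
This vanishes for linear $\dot H$, since then $D\dot H=0$ and $\tau$ has constant top coefficient. So $\phi\in\Val^G$, say $\phi=\sum a_j\mu_{L_j}$. Comparing variations, we see that the top coefficient of $(\tau-\sum a_j\tau_{L_j})e^{DH_K}$ vanishes identically for every smooth $K$. At a given point, $r$ is an arbitrary positive definite matrix. By the first fundamental theorem for $SL_2$, the forms $e^{DH_K}$ therefore span the $SL_2$-invariants of the fibre. The pairing on these invariants is perfect, so $\tau=\sum a_j\tau_{L_j}$.

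For $F\in\cD^G$ we have $[F](K)=\int F\tau_K$. Thus $[F]=0$ exactly when $F$ annihilates the closed forms, that is, when $F\in\cN$. Surjectivity in (1) follows from \eqref{eq:mu}, which also shows that the $\bar F_L$ span $\cD^G/\cN$.

It now suffices to prove (2) for $F'=\bar F_L$, where it is the identity $[F]*\mu_L=[F\tau_L]$. Likewise (4) reduces to $F=\bar F_L$, because restriction to $S\cap V'$ commutes with the five operators. There it follows from $H_{\pi L}=H_L|_{V'}$. In (3), the map is onto by the first paragraph, and the two spaces have the equal dimensions $\dim\Val^G_{m-k}$ and $\dim\Val^G_k$.
\end{proof}

\subsection{Kinematic formulas}

\begin{proposition}\label{prop:kin}
Let $e_\alpha,e^\alpha$ be dual bases of the even part of $\cD^G$. For $F\in\cD^G$,
\begin{align}
a_G([F])(K,L)&=\sum[Fe_\alpha](K)\,[e^\alpha](L),\label{eq:kin1}\\
k_G(\chi)(K,L)=a_G(\vol)(K,L)&=\vol(K)+\sum[e_\alpha](K)\int e^\alpha F_L .\label{eq:kin2}
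\end{align}
\end{proposition}

\begin{proof}
The left sides are $[F\tau_L](K)$ and $\vol(K)+[\bar F_L](K)$. Expand $\tau_L$ and $\bar F_L$ in the basis $e_\alpha$.
\end{proof}

\section{The quaternionic case}

\subsection{Statement of the main theorem}\label{sec:statement}

For $3\times3$ matrices put $Q\times W=(Q+W)^\#-Q^\#-W^\#$. The defining relations of $\cQ$ are the following, where $A$ runs over the real symmetric matrices:
\begin{equation}\label{eq:rel}
\begin{gathered}
c^2=\det Q-t\tr(QU)+\tfrac94t^2z,\qquad 2cU=Q\times W,\\
cW=\tr(QU)\,Q-2QUQ-tzQ,\\
(\tr AU)^2=z\tr(A^\#Q),\qquad (\tr AU)\,W=czA,\\
(\tr AW)^2=z\big((\tr AQ)^2-2\tr(AQAQ)\big),\\
zU=zW=0,\qquad z^2=0 .
\end{gathered}
\end{equation}
A real $3\times3$ matrix $M$ defines an endomorphism $F\mapsto F(M)$ of $\cQ$. It fixes $t$ and, with $d=\det M$, acts by
\begin{equation}\label{eq:action}
\begin{gathered}
Q\mapsto MQM^{\top},\qquad U\mapsto (M^\#)^{\top}UM^\#,\qquad W\mapsto d\,MWM^{\top},\\
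c\mapsto dc,\qquad z\mapsto d^2z .
\end{gathered}
\end{equation}
Indeed, these substitutions preserve the linear span of the relations. Put
\begin{equation}\label{eq:Delta}
\Delta=(u^2-\tr Q)^2-4\tr Q^\#-8uc+8t\tr U+\frac{4t}u\tr W-\frac{12t^2}{u^2}z .
\end{equation}
From now on, $k!f_k$ denotes the term of degree $k$ of $u\Delta^{-1/2}$ at $u=1-t$. Then $f_k(M)$ is a polynomial in $M$ with coefficients in $\cQ$. Let $\Box$ be the matrix of operators $\Box_{jl}=\sum_\alpha\partial^2/\partial M_{\alpha j}\partial M_{\alpha l}$, and let $\mathsf L=\tr\Box$. For $k\ge1$ define a symmetric matrix $g_k(M)$ and a scalar $h_k(M)$ by
\begin{align}
t\,g_k(M)&=(k+3)\,Qf_k(M)-(k+1)\,\Box f_{k+2}(M),\label{eq:g}\\
t^2h_k(M)&=(k+1)\big[(\tr Q)^2f_k(M)-2\tr Q\;\mathsf Lf_{k+2}(M)+\mathsf L^2f_{k+4}(M)\big]\label{eq:h}\\
&\qquad+8t\tr U\,f_k(M).\notag
\end{align}
The displayed factors $Q$ and $U$ are not transformed by $M$. We shall see that the divisions by $t$ can be carried out uniquely in $\cQ$. Finally, let $J_n$ be the $\R[t]$-span of
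\[
\partial^\alpha_Mf_k(\one),\quad \partial^\alpha_M(g_k)_{jl}(\one),\quad \partial^\alpha_Mh_k(\one),\qquad 0\le|\alpha|<k-n,
\]
where $\one$ is the identity matrix. The group $Sp(1)$ acts on $\Val^{Sp(n)}$ through $Sp(1)/\{\pm1\}=SO(3)$.

\begin{theorem}\label{thm:main}\hfill
\begin{itemize}
\item $\cQ$ is a free module over the polynomial ring $\R[t,Q]$, with basis the sixteen elements $1,c,U_{jl},W_{jl},z,cz$ $(j\le l)$.
\item For each $n\ge1$ there is a surjective, $SO(3)$-equivariant homomorphism of graded algebras $\varphi_n:\cQ\to\Val^{Sp(n)}$ with kernel $J_n$.
\item The $\varphi_n$ are compatible with the restrictions $\Val^{Sp(n+1)}\to\Val^{Sp(n)}$.
\end{itemize}
\end{theorem}

Since $\cQ$ is generated in degrees $\le4$, the listed elements of degree $\le4n+4$ already generate $J_n$ as an ideal.

\begin{corollary}\label{cor:sub}
There are isomorphisms
\[
\Val^{Sp(n)U(1)}\simeq\cQ^{SO(2)}/J_n^{SO(2)},\qquad \Val^{Sp(n)Sp(1)}\simeq\cQ^{SO(3)}/J_n^{SO(3)}.
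\]
The second algebra is generated by the eight elements
\[
t,\quad \tr Q,\quad c,\quad \tr U,\quad \tr Q^2,\quad \tr W,\quad z,\quad \tr QU .
\]
\end{corollary}

\begin{proof}
Taking invariants of a compact group is exact. The symmetric matrix covariants of $Q$ are generated over the invariants by $\one,Q,Q^2$. So $\cQ^{SO(3)}$ is spanned over $\R[t,\tr Q,\tr Q^2,\det Q]$ by $1,c,z,cz$ and $\tr Q^jU$, $\tr Q^jW$ with $0\le j\le2$. The first relation in \eqref{eq:rel} eliminates $\det Q$. The traces of the second against $\one$ and $Q$ eliminate $\tr QW$ and $\tr Q^2W$. The trace of the third eliminates $\tr Q^2U$.
\end{proof}

{\bf Remark.} The first few polynomials are $f_1=t$, $2f_2=t^2+\tr Q$, and
\begin{align*}
6f_3&=t^3+3t\tr Q+4c,\\
24f_4&=t^4+6t^2\tr Q+16tc+(\tr Q)^2+2\tr Q^\#-4t\tr U,\\
3\tr g_3(\one)&=-3t^2\tr Q-(\tr Q)^2+16t\tr U+2\tr W .
\end{align*}
For $n=2$, the relations $f_3,tf_3,f_4,\tr g_3(\one)$ reduce the dimensions $1,1,2,4,8$ of $\cQ^{SO(3)}$ to $1,1,2,3,5$, in agreement with \cite{BS}. For $M=\operatorname{diag}(1,0,0)$ the series becomes $u/(u^2-Q_{11})$. With $Q_{11}=t^2-4s$, its terms are nonzero multiples of Fu's polynomials.

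\subsection{First deductions}

Let $V=\HH^n$, with $Sp(n)$-invariant orthogonal complex structures $I_1,I_2,I_3=I_1I_2$. Define invariant forms with values in $\R^3$ by
\[
p_j=I_jx\cdot\xi_1,\quad q_j=I_jx\cdot\xi_2,\quad X_j=I_j\xi_1\cdot\xi_1,\quad Y_j=I_j\xi_1\cdot\xi_2,\quad Z_j=I_j\xi_2\cdot\xi_2 .
\]
By \eqref{eq:nabla},
\begin{equation}\label{eq:table}
\begin{aligned}
\nabla_1(p,q,X,Y,Z)&=(X,\,Y,\,0,\,-tp,\,-2tq),\\
\nabla_2(p,q,X,Y,Z)&=(Y,\,Z,\,2tp,\,tq,\,0).
\end{aligned}
\end{equation}
Let $\Lambda$ be the exterior algebra on six symbols $p_j,q_j$, and let $\cA=\Lambda\ot\R[t,X,Y,Z]$. The same formulas define $\nabla_a$ and the action of $SL_2$ on $\cA$. A matrix $M$ acts on $\cA$ by multiplying the five vectors $p,q,X,Y,Z$. This action, again written $F\mapsto F(M)$, commutes with $\nabla_a$ and $SL_2$. For $M\in SO(3)$ it is the action of $Sp(1)$. We complexify when convenient, without changing notation.

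Let $\theta$ be the $3\times3$ matrix with columns
\[
iY,\qquad \tfrac i2(X-Z),\qquad \tfrac12(X+Z).
\]
Let $\vartheta$ be formed in the same way from the vector products $p\times p$, $p\times q$, $q\times q$ in place of $X,Y,Z$. The group $SL_2(\C)$ acts on $\theta$ and $\vartheta$ by right multiplication by $SO(3,\C)$. Put
\begin{gather*}
b_{jl}=\tfrac12(p_jq_l+p_lq_j),\qquad \omega=\tr b,\qquad \ell=t+\tr\theta,\\
\gamma_1=-ip_1+iq_2-q_3,\qquad \gamma_2=iq_1+ip_2+p_3,\qquad \lambda=\ell-\gamma_1\gamma_2 .
\end{gather*}
Direct expansion gives
\begin{equation}\label{eq:ell}
\nabla_a\ell=t\gamma_a,\qquad \Omega\ell=t(\ell-t),\qquad \gamma_1\gamma_2=\omega+\tr\vartheta .
\end{equation}

\begin{lemma}\label{lm:forms}
The natural map $\cA\to\cD^{Sp(n)}$ is onto. Its kernel is generated by the $SL_2$-orbit of $\lambda^n$.
\end{lemma}

\begin{proof}
Put $r=n-1$. The tangent space at $x$ is the sum of $\operatorname{span}(I_jx)$ and $\HH^r$. Hence $\cD^{Sp(n)}=\Lambda\ot\mathcal H$, where
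\[
\mathcal H=\bigwedge(\C^{2r}\ot\C^4)^{Sp(r)},\qquad \C^4=\C^2\ot\C^2,
\]
and $SL_2$ acts on the last factor. The $\HH^r$-components of $t$ and $\theta$ are $t^\circ=t-\omega$ and $\theta^\circ=\theta-\vartheta$. These ten forms correspond to a basis of $\Sym^2\C^4$, independently of $r$. Thus
\[
\cA=\Lambda\ot\Sym(\Sym^2\C^4)=\Lambda\ot\bigoplus_\mu S_{2\mu}\C^4,
\]
where $\mu$ runs over the partitions with at most four parts and $S_{2\mu}$ is the Schur functor.

By the first fundamental theorem for the symplectic group and skew duality, $\mathcal H$ is the quotient $\bigoplus_{\mu_1\le r}S_{2\mu}\C^4$ of $\Sym(\Sym^2\C^4)$; see \cite{Ho,B4}. By Abeasis's theorem \cite{Ab}, the ideal generated by $S_{2\nu}\C^4$ is $\bigoplus_{\mu\supset\nu}S_{2\mu}\C^4$. So the kernel is generated by $\Sym^{2n}\C^4$, which is the span of the $(w^2)^n$ for $w\in\C^4$.

Now $\lambda=t^\circ+\tr\theta^\circ$. On a quaternionic line in $\HH^r$, let $(p'_0,p')$ and $(q'_0,q')$ be the coordinates of $\xi_1$ and $\xi_2$ in an orthonormal basis $v,I_1v,I_2v,I_3v$. On this line
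\begin{gather*}
t=p_0'q_0'+p'\cdot q',\qquad Y=p_0'q'+q_0'p'+p'\times q',\\
X=2p_0'p'+p'\times p',\qquad Z=2q_0'q'+q'\times q'.
\end{gather*}
So $\lambda$ restricts to the decomposable form $(p_0'+\gamma_1')(q_0'+\gamma_2')$. It follows that $\lambda$ has rank one in $\Sym^2\C^4$, say $\lambda=w_0^2$. Since $\langle\lambda\rangle=t^\circ\ne0$, the $2\times2$ matrix $w_0$ is invertible. The multiples of its $SL_2$-translates are therefore dense in $\C^4$, and the orbit of $\lambda^n$ spans $\Sym^{2n}\C^4$.
\end{proof}

In particular $\cA\to\cD^{Sp(n)}$ is bijective in degrees $<n$. So the algebraic identities of Section \ref{sec:double} hold in $\cA$. Let $\cR\subset\cA$ be the subalgebra of closed elements.

\begin{proposition}\label{prop:phi}
We have $\cR=\R\oplus D\cA$, and the Poincar\'e series of $\cR$ is
\begin{equation}\label{eq:series}
\frac{1+7y^3+7y^4+y^7}{(1-y)(1-y^2)^6}.
\end{equation}
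The rules $\varphi_n(1)=\chi$ and $\varphi_n(DF)=\FF[F]$ define an equivariant surjection of graded algebras $\cR\to\Val^{Sp(n)}$, compatible with restriction. Its complexified kernel is $D(\lambda^n\cA)$.
\end{proposition}

\begin{proof}
Fix $k\ge1$ and take $n$ large. By Proposition \ref{prop:model}, $D$ maps $(\cA/\cN)_{k-1}$ isomorphically onto $\cR_k$, and $\dim\cR_k=\dim\Val_k^{Sp(n)}$. By \cite[Theorems 1.1 and 1.2]{B4}, these stable dimensions have the generating function
\[
\frac{1-3y+6y^2-3y^3+y^4}{(1-y)^7(1+y)^3},
\]
which equals \eqref{eq:series}. Since $\ker D=\cN$ in $\cA$, the map $\varphi_n$ is well defined for every $n$. It is multiplicative because $DF\,DF'=D(F\,DF')$. The remaining claims follow from Theorem \ref{thm:known}, Proposition \ref{prop:model}, Lemma \ref{lm:forms} and the $SL_2$-invariance of $D$.
\end{proof}

\subsection{Identifying $\cR$}

Put $\kappa=\tr(\theta^\top\vartheta)$, and define real elements of $\cR$ by
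\begin{equation}\label{eq:gens}
\begin{gathered}
Q=-Db,\qquad c=-\tfrac16D\kappa,\qquad U=-\tfrac23D(b^\#),\\
W=-D(\kappa b),\qquad z=-2D(b_{11}b_{22}b_{33}).
\end{gathered}
\end{equation}
Also $t=D1$. We have $b(M)=MbM^\top$ and $\vartheta(M)=(M^\#)^\top\vartheta$, and $b_{11}b_{22}b_{33}$ spans $\Lambda^6$. So these elements transform according to \eqref{eq:action}.

In terms of the triple product, $\det\theta=\frac12[X,Y,Z]$ and
\[
\kappa=\tfrac12[X,q,q]+\tfrac12[Z,p,p]-[Y,p,q].
\]
By \eqref{eq:table}, $\nabla_1\kappa=2[X,Y,q]+[X,p,Z]$ and $\nabla_2\nabla_1\kappa=6\det\theta+4t\kappa$. Similarly $Db_{jj}=Y_j^2-X_jZ_j-2tb_{jj}$. Hence
\begin{equation}\label{eq:Qc}
Q=\theta\theta^\top+2tb,\qquad c=\det\theta+\tfrac12t\kappa .
\end{equation}

We compute in $\cR$ by passing to a small quotient of $\cA$. The \emph{slice} is the quotient defined by $\theta=\one$ and $\gamma_1=\gamma_2=0$. It is the exterior algebra on $p_1,q_1,p_2,q_2$ over $\C[t]$. We write $\doteq$ for equality in the slice.

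\begin{lemma}\label{lm:slice}
If $F\in\cR$ and $F(M)\doteq0$ for all $M$, then $F=0$.
\end{lemma}

\begin{proof}
Suppose $F\ne0$, and let $F_0$ be its part of lowest degree in $p,q$. Replacing $F$ by some $F(M)$ with $M$ invertible, we may assume that $F_0|_{\theta=\one}\neq0$. By \eqref{eq:table}, $F_0$ is killed by $\iota_1=X\cdot\partial_p+Y\cdot\partial_q$ and $\iota_2=Y\cdot\partial_p+Z\cdot\partial_q$. At $\theta=\one$ we have
\begin{equation}\label{eq:point}
X=(0,-i,1),\qquad Y=(-i,0,0),\qquad Z=(0,i,1).
\end{equation}
So $\iota_1\gamma_2=-\iota_2\gamma_1=3$ and $\iota_1\gamma_1=\iota_2\gamma_2=0$. The common kernel of $\iota_1,\iota_2$ in $\Lambda$ is therefore the exterior algebra on a complement of $\operatorname{span}(\gamma_1,\gamma_2)$. It injects into the slice, so $F\not\doteq0$.
\end{proof}

We identify scalars with scalar matrices, and put $\eps=b_{11}b_{22}$.

\begin{lemma}\label{lm:values}
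For symmetric matrices $A,B$,
\begin{equation}\label{eq:bb}
\tr(Ab)\tr(Bb)\doteq\eps\,(\tr A\tr B-\tr AB).
\end{equation}
Moreover $\vartheta_{jj}\doteq2b_{jj}-\omega$, and
\begin{gather*}
Q\doteq1+2tb,\qquad c\doteq1-\tfrac12t\omega,\qquad z\doteq18\eps,\\
U\doteq2\omega-3b+5t\eps,\qquad W\doteq6b-\omega-12t\eps .
\end{gather*}
\end{lemma}

\begin{proof}
Combine $M\in SO(3)$ with an element of $SL_2(\C)$ so that $\theta\mapsto M\theta M^{-1}$. This automorphism fixes $\ell$. It therefore preserves $\operatorname{span}(\gamma_1,\gamma_2)$ and descends to the slice. It fixes the top element $\eps$ of the slice and conjugates $b,\vartheta,Q,U,W$. So it suffices to check \eqref{eq:bb} for diagonal $A=B$, where it is clear since $b_{jj}^2=0$. Likewise it suffices to check the other identities on one diagonal entry. From \eqref{eq:bb},
\begin{equation}\label{eq:bb2}
\omega b\doteq2\eps,\qquad \omega^2\doteq6\eps,\qquad b^2\doteq-\eps,\qquad b^\#\doteq\tfrac32\eps .
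\end{equation}
Since $p_3\doteq-i(q_1+p_2)$ and $q_3\doteq-i(p_1-q_2)$, we get
\[
b_{33}\doteq b_{11}+b_{22}+p_1p_2+q_1q_2=b_{11}+b_{22}+\vartheta_{33}.
\]
The values of $Q$ and $c$ now follow from \eqref{eq:Qc} and $\kappa\doteq-\omega$.

At the point \eqref{eq:point}, the pair $(\nabla_1,\nabla_2)$ takes $b_{11}$ to $(ip_1,-iq_1)$ and $b_{22}$ to $(-iq_2,-ip_2)$. For these two forms the last two terms of \eqref{eq:leibniz} thus add up to $\vartheta_{33}$. As $b^\#_{33}=\frac32b_{11}b_{22}$, we obtain
\begin{align*}
-U_{33}&\doteq-b_{11}Q_{22}-b_{22}Q_{11}-t\eps+\vartheta_{33}\doteq3b_{33}-2\omega-5t\eps,\\
-\tfrac12z&\doteq3(-\eps+b_{33}\vartheta_{33})\doteq-9\eps .
\end{align*}
Finally, $c$ is closed, so $t\nabla_a\kappa=-2\nabla_a\det\theta\doteq-2t\gamma_a\doteq0$. Hence
\[
-W\doteq-6cb-\kappa Q-t\kappa b\doteq\omega-6b+12t\eps .\qedhere
\]
\end{proof}

The bilinear form \eqref{eq:bb} is nondegenerate. So the six $b_{jl}$ form a basis of the quadratic part of $\Lambda/(\gamma_1,\gamma_2)$.

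\begin{proposition}\label{prop:stable}
The elements \eqref{eq:gens} define an isomorphism $\cQ\simeq\cR$, and the first assertion of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
The span of the relations \eqref{eq:rel} is stable under \eqref{eq:action}. By Lemma \ref{lm:slice} it is enough to verify them in the slice. From Lemma \ref{lm:values} and \eqref{eq:bb2},
\begin{gather*}
c^2\doteq1-t\omega+\tfrac32t^2\eps,\quad \det Q\doteq1+2t\omega+18t^2\eps,\quad \tr QU\doteq3\omega+57t\eps,\\
2cU\doteq4\omega-6b+4t\eps\doteq Q\times W,\qquad cW\doteq6b-\omega-15t\eps,\\
\tr(QU)\,Q\doteq3\omega+69t\eps,\qquad QUQ\doteq2\omega-3b+33t\eps .
\end{gather*}
This gives the first three relations. By \eqref{eq:bb},
\begin{gather*}
(\tr AU)^2\doteq18\eps\tr A^\#,\qquad \tr AU\,\tr BW\doteq18\eps\tr AB,\\
(\tr AW)^2\doteq18\eps\big((\tr A)^2-2\tr A^2\big).
\end{gather*}
Since $\eps b\doteq0$, the others follow. We thus have a homomorphism $\cQ\to\cR$. By the form of the relations, the sixteen elements span $\cQ$ over $\R[t,Q]$.

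Suppose that their images satisfy a nontrivial linear relation with polynomial coefficients. Since $t$ is not a zero divisor in $\cA$, we may assume that the relation remains nontrivial at $t=0$. Set $t=0$, apply an invertible $M$, and pass to the slice. The coefficients are now evaluated at $MM^\top$. The degree in $p,q$ separates the three groups $\{1,c\}$, $\{U,W\}$ and $\{z,cz\}$. The substitution $M\mapsto-M$ separates the two members of each group. The six entries of $2\omega-3b$ are independent, as are those of $6b-\omega$. So all coefficients vanish at every positive definite matrix, a contradiction.

Hence $\cQ$ is free with the stated basis and injects into $\cR$. Both algebras have the Poincar\'e series \eqref{eq:series}.
\end{proof}

\subsection{The generating function}

\begin{lemma}\label{lm:f}
$D(\ell^k)=k!\,tf_k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
We work with formal series in $u^{-1}$. Put
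\[
\Phi(u,\theta)=(u^2-\tr\theta\theta^\top)^2-4\tr(\theta\theta^\top)^\#-8u\det\theta .
\]
Let $g_w\in SO(3)$ be conjugation by a unit quaternion $w$. For $\theta=\operatorname{diag}(x_1,x_2,x_3)$, the quadratic form $\tr(\theta g_w)$ in $w$ has the four eigenvalues $\pm x_1\pm x_2\pm x_3$ with an even number of minus signs. Its characteristic polynomial is $\Phi(u,\theta)$. The mean of $(w^\top Bw)^{-2}$ over $S^3$ is $(\det B)^{-1/2}$. Therefore
\[
\int_{SO(3)}(u-\tr\theta g)^{-2}\,dg=\Phi(u,\theta)^{-1/2},
\]
first for diagonal $\theta$, and then for all $\theta$ by invariance. By \eqref{eq:ell}, for a parameter $\nu$,
\begin{equation}\label{eq:nu}
\big\langle(u-\tr\theta-\nu\gamma_1\gamma_2)^{-2}\big\rangle=\Psi_\nu^{-1/2},\qquad \Psi_\nu:=\Phi(u-\nu\omega,\theta+\nu\vartheta).
\end{equation}
Again by \eqref{eq:ell},
\[
t^{-1}D\frac1{u-\tr\theta}=\Big\langle\frac u{(u-\tr\theta)^2}+\frac{2t\gamma_1\gamma_2}{(u-\tr\theta)^3}\Big\rangle=u\,\Psi_{t/u}^{-1/2}.
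\]
At $u=1-t$ the left side is $t^{-1}\sum D(\ell^k)$. It remains to prove that $\Psi_{t/u}=\Delta$.

The last display shows that the coefficients of $\Psi_{t/u}$ are closed, so Lemma \ref{lm:slice} applies. Both $\Psi_{t/u}$ and $\Delta$ are $SO(3)$-invariant. By this and the symmetry of the slice, it suffices to take $M=\operatorname{diag}(m_1,m_2,m_3)$. Put $a_j=m_j^2$ and $d=\det M$, and let $\sigma_1,\sigma_2$ be the first two elementary symmetric functions of the $a_j$. Then
\[
\Psi_\nu(M)\doteq\Phi\Big(u-\nu\sum a_jb_{jj},\,M+\nu M^\#\vartheta\Big)\doteq\Delta_0+\nu\Delta_1+\nu^2\Delta_2,
\]
where $\Delta_0=(u^2-\sigma_1)^2-4\sigma_2-8ud$.

Only the diagonal entries $\vartheta_{jj}\doteq2b_{jj}-\omega$ contribute to first order. So $\Delta_1=\sum n_jb_{jj}$, where $n_1$ is the derivative of $\Delta_0$ with respect to $(u,m_1,m_2,m_3)$ in the direction $(-a_1,m_2m_3,-m_1m_3,-m_1m_2)$. That is,
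\[
n_1=-4a_1u^3+4du^2+(4\sigma_1a_1+8\sigma_2-16a_2a_3)u+(24a_1-4\sigma_1)d,
\]
and $n_2,n_3$ are obtained by cyclic permutation.

Since $(\gamma_1\gamma_2)^2=0$, the expression \eqref{eq:nu} is affine in $\nu$. This forces
\begin{align*}
\Delta_0\Delta_2&=\tfrac34\Delta_1^2=\tfrac32\eps\sum_{j<l}n_jn_l\\
&=24\eps\big(\sigma_2u^6-2d\sigma_1u^5-(9d^2+2\sigma_1\sigma_2)u^4+\dots\big).
\end{align*}
As $\Delta_2$ is a polynomial in $u$, we find $\Delta_2=24\eps(\sigma_2u^2-2d\sigma_1u-9d^2)$. On the other hand, substituting \eqref{eq:action} and Lemma \ref{lm:values} into \eqref{eq:Delta} gives
\[
\Delta(M)\doteq\Delta_0+\frac tu\Delta_1+\frac{t^2}{u^2}\Delta_2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:fgh}
For $k\ge1$,
\begin{gather*}
D\big(\lambda(M)^{k-1}\big)=k!\,f_k(M),\qquad D\big(\lambda(M)^{k-1}b\big)=\tfrac12(k-1)!\,g_k(M),\\
D\big(\lambda(M)^{k-1}\omega^2\big)=\tfrac14(k-1)!\,h_k(M).
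\end{gather*}
In particular $g_k$ and $h_k$ have coefficients in $\cQ$.
\end{lemma}

\begin{proof}
We omit the argument $M$ from $\ell$, $\lambda$ and $f_k$. By \eqref{eq:ell}, $\Omega(\ell^k)=kt(\ell^k-t\lambda^{k-1})$. Multiply by an $SL_2$-invariant $P$ and apply $D$. Using Lemmas \ref{lm:D} and \ref{lm:f} and $\Omega P=DP-tP$, we obtain
\begin{equation}\label{eq:P}
kt\,D(\lambda^{k-1}P)=(k+1)D(\ell^kP)-k!\,f_k\,DP .
\end{equation}
We have $2tb=Q-\theta\theta^\top$ and $\Box\,\ell^{k+2}=(k+2)(k+1)\,\ell^k\theta\theta^\top$. Hence
\begin{align*}
2D(\ell^kb)&=k!\,(Qf_k-\Box f_{k+2}),\\
4t\,D(\ell^k\omega^2)&=k!\,\big((\tr Q)^2f_k-2\tr Q\;\mathsf Lf_{k+2}+\mathsf L^2f_{k+4}\big).
\end{align*}
Now take $P=1,b,\omega^2$ in \eqref{eq:P}, so that $DP=t,-Q,-2\tr U$ respectively, and compare with \eqref{eq:g} and \eqref{eq:h}.
\end{proof}

\subsection{Proof of the theorem}

By Propositions \ref{prop:phi} and \ref{prop:stable}, it remains to show that the complexification of $J_n$ is $D(\lambda^n\cA)$. A derivative of $\lambda(M)^{k-1}$ of order less than $k-n$, taken at $M=\one$, is divisible by $\lambda^n$. So Lemma \ref{lm:fgh} gives $J_n\subset D(\lambda^n\cA)$.

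For the converse, let $\mathcal O_s$ be the set of $F\in\cA$ such that all derivatives of $D(F(M))$ of order $\le s$ at $M=\one$ lie in $J_n$. This is a $\C[t]$-module containing $\cN$. The Lie algebra $\mathfrak{gl}_3$ acts on $\cA$ by derivations, and it maps $\mathcal O_{s+1}$ into $\mathcal O_s$. Call $P\in\cA$ \emph{good} if
\[
\lambda^kP\in\mathcal O_{k-n}\qquad\text{for all }k\ge n .
\]
It suffices to prove that every element is good, and then to take $k=n$.

\smallskip
\emph{Step 1. If a $\mathfrak{gl}_3$-stable subspace consists of good elements, then its products with the components of
\begin{equation}\label{eq:shift}
X-2\gamma_1p,\qquad Y-\gamma_1q-\gamma_2p,\qquad Z-2\gamma_2q
\end{equation}
are good.}

For $P$ in the subspace and $\eta\in\mathfrak{gl}_3$,
\[
(k+1)\lambda^k(\eta\lambda)P=\eta(\lambda^{k+1}P)-\lambda^{k+1}\eta P\in\mathcal O_{k-n}.
\]
Here $y=\eta\ell$ is an arbitrary linear form in $X,Y,Z$, and
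\[
\eta\lambda=y-t^{-1}(\nabla_1y\,\gamma_2+\gamma_1\nabla_2y).
\]
By \eqref{eq:table}, the choices $y=X_j,Y_j,Z_j$ give the components of \eqref{eq:shift}.

\smallskip
\emph{Step 2. Let $s$ be odd. If $\Lambda^{s-1}$ is good, then $\gamma_1\Lambda^s$ and $\gamma_2\Lambda^s$ are good.}

By \eqref{eq:ell} and the commutation relations, $\nabla_1\gamma_1=-E_+\ell$ and $\nabla_1\gamma_2=\ell-t+\frac12E_0\ell$. So $\nabla_1\lambda=\gamma_1(\ell+\frac12E_0\ell)+\gamma_2E_+\ell$. Since $\gamma_a\lambda=\gamma_a\ell$, it follows that
\[
\nabla_1(\lambda^k)=k\gamma_1\ell^k+\tfrac12\gamma_1E_0(\ell^k)+\gamma_2E_+(\ell^k).
\]
Let $P\in\Lambda^s$. Modulo $\cN$ we may move $E_0$ and $E_+$ off the factor $\ell^k$. Using $\frac12E_0\gamma_1+E_+\gamma_2=-\frac12\gamma_1$, we get
\[
0\equiv\nabla_1(\lambda^kP)\equiv\lambda^k\big[\gamma_1(k+\tfrac12-\tfrac12E_0)P-\gamma_2E_+P+\nabla_1P\big]\pmod\cN .
\]
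On $\Lambda$ we have $E_0=p\cdot\partial_p-q\cdot\partial_q$ and $E_+=p\cdot\partial_q$, while $\nabla_1=X\cdot\partial_p+Y\cdot\partial_q$. By Step 1, $\nabla_1P$ differs by a good element from
\[
\gamma_1(2p\cdot\partial_p+q\cdot\partial_q)P+\gamma_2E_+P .
\]
The terms $\gamma_2E_+P$ cancel, and we are left with
\[
\big(k+\tfrac12+\tfrac32s\big)\,\lambda^k\gamma_1P\in\mathcal O_{k-n}.
\]
The coefficient is positive, so $\gamma_1P$ is good. The same computation with $\nabla_2$ treats $\gamma_2P$ and yields the same coefficient. It uses $\nabla_2\lambda=\gamma_2(\ell-\frac12E_0\ell)+\gamma_1E_-\ell$ and $\frac12E_0\gamma_2-E_-\gamma_1=\frac12\gamma_2$.

\smallskip
\emph{Step 3. Every element of $\Lambda$ is good.}

Odd elements are good because $D$ kills them. The element $1$ is good by Lemma \ref{lm:fgh}. Let $s$ be odd and assume that $\Lambda^{s-1}$ is good. Choose a basis $P_j$ of $\gamma_1\Lambda^s+\gamma_2\Lambda^s$; it is good by Step 2. By \eqref{eq:bb}, we can complete it to a basis of $\Lambda^{s+1}$ by adding elements $P'_l$: the entries of $b$ if $s=1$, the element $\omega^2$ if $s=3$, and nothing if $s=5$.

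For $M$ near $\one$, the $P_j(M)$ and the $P'_l$ still form a basis. So for $P\in\Lambda^{s+1}$ the function $D(\lambda(M)^kP(M))$ is a combination of
\[
D\big(\lambda(M)^kP_j(M)\big)\qquad\text{and}\qquad D\big(\lambda(M)^kP'_l\big),
\]
with scalar coefficients that are smooth in $M$. The derivatives of order $\le k-n$ of these functions at $\one$ lie in $J_n$. For the first kind this holds because $P_j$ is good, and for the second by Lemma \ref{lm:fgh}. So $P$ is good.

\smallskip
Finally, the elements of $\cA$ of degree at most $s$ in $X,Y,Z$ form a $\mathfrak{gl}_3$-stable subspace. For $s=0$ it is good by Step 3. By Step 1 and induction it is good for every $s$. This proves Theorem \ref{thm:main}. \qed

\subsection{The quaternionic kinematic formulas}

Let $T$ be the symmetric $4\times4$ matrix over $\cA$ defined by
\[
w^\top Tw=t^\circ+\tr(\theta^\circ g_w),\qquad w\in S^3 .
\]
For a partition $\mu=(\mu_1,\dots,\mu_4)$, let $\phi_\mu$ be the zonal polynomial of a $4\times4$ matrix, normalized to equal $1$ at the identity. Put
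\[
d_\mu=\dim S_{2\mu}\C^4=\prod_{j<l}\frac{2\mu_j-2\mu_l+l-j}{l-j}.
\]
Primes will mark the second factor of the graded tensor product $\cA\ot\cA$.

\begin{theorem}\label{thm:kin}
Let $\sum e_\alpha\ot e^\alpha$ be the part, even in both factors, of the polynomial
\[
\frac{3}{16^{n-1}\pi^{2n}(2n+1)!}\ \prod_{j=1}^3(p_j-p_j')(q_j-q_j')\sum_{\mu_1<n}d_\mu\,(\det T')^{n-1}\phi_\mu(TT'^{-1}).
\]
Then the additive kinematic formulas and the principal kinematic formula of $Sp(n)$ are \eqref{eq:kin1} and \eqref{eq:kin2}. The remaining kinematic formulas are
\[
k_{Sp(n)}\big(\varphi_n(DF)\big)=\sum\varphi_n\big(D(Fe_\alpha)\big)\ot\varphi_n(De^\alpha),\qquad F\in\cA .
\]
The formulas for $Sp(n)U(1)$ and $Sp(n)Sp(1)$ are obtained by averaging $e^\alpha$ over $SO(2)$ and $SO(3)$ respectively.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:kin} and Theorem \ref{thm:known}, we must show that the polynomial represents the tensor dual to the pairing on the even part of $\cD^{Sp(n)}=\Lambda\ot\mathcal H$. This pairing is the product of $|S^{4n-1}|=2\pi^{2n}/(2n-1)!$ and the top-coefficient pairings of $\Lambda$ and $\mathcal H$. For $\Lambda$ the dual tensor is $\delta=\prod(p_j-p_j')(q_j-q_j')$, because $\delta\,P(p',q')=\delta\,P(p,q)$.

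Put $r=n-1$. The forms $w^\top Tw$ are $SL_2$-translates of $\lambda=w_0^2$, and the corresponding translate of $w_0$ depends linearly and injectively on $w$. So $T$ is the generic symmetric matrix in a basis of $\C^4$, and $GL_4$ acts on it by congruence. The pairing on $\mathcal H$ is semi-invariant under $GL_4$. It therefore pairs $S_{2\mu}\C^4$ only with $S_{2\mu^*}\C^4$, where $\mu^*_j=r-\mu_{5-j}$.

The semi-invariants in $S_{2\mu}\C^4\ot S_{2\mu^*}\C^4$ form a line, spanned by $(\det T')^r\phi_\mu(TT'^{-1})$; cf.\ \cite[Chapter XI]{FK}. The $\mu$-component of the dual tensor is a multiple of this element. Multiplying its two factors must give top coefficient $d_\mu$. So the multiple is $d_\mu/C$, where $C$ is the top coefficient of $(\det T)^r$.

For symmetric $B$, the top coefficient of $\exp\tr(BT)$ is a Pfaffian proportional to $(\det B)^r$. Since $\tr T=4t^\circ$, it equals $\det(4B)^r$. We use the Cayley identity for symmetric $4\times4$ matrices \cite[Chapter VII]{FK},
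\[
\det(\partial_B)(\det B)^s=s(s+\tfrac12)(s+1)(s+\tfrac32)(\det B)^{s-1}.
\]
It gives
\[
C=256^r\prod_{s=1}^rs(s+\tfrac12)(s+1)(s+\tfrac32)=\frac{16^r(2r+1)!\,(2r+3)!}6 .
\]
Thus $(C\,|S^{4n-1}|)^{-1}$ is the stated constant.
\end{proof}

\section{Open questions}

{\bf 1.} What is a minimal set of generators of $J_n$? Our list is redundant and grows with $n$, whereas two relations suffice for $U(n)$. In particular, is $J_n^{SO(3)}$ generated by a number of elements that is bounded independently of $n$?

{\bf 2.} Theorem \ref{thm:main} gives a monomial basis of $\Val_k^{Sp(n)}$ for $k\le n$, and a spanning set in all degrees. Is there a simple rule for choosing a basis in every degree? One would like such a basis to make the coefficients in Theorem \ref{thm:kin} into closed products, and to have explicit Klain functions, as in \cite{BF2}.

{\bf 3.} The invariant valuation algebras of the complex space forms are all isomorphic to $\Val^{U(n)}$ \cite{BFS}. Are those of the quaternionic projective and hyperbolic spaces isomorphic to $\cQ^{SO(3)}/J_n^{SO(3)}$?

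\end{document}
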